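\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\bg}{\boldsymbol{g}}
\newcommand{\bY}{\boldsymbol{Y}}
\newcommand{\bZ}{\boldsymbol{Z}}
\newcommand{\bW}{\boldsymbol{W}}
\newcommand{\wO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
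\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\est}{est}
\DeclareMathOperator{\val}{val}

\title{Privately Releasing Halfspace Queries in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a differentially private algorithm that takes a database of points in $\{0,1\}^d$ and publishes a summary from which the fraction of points in any halfspace can be computed to within $0.01$. Both the running time and the number of records needed are $2^{\wO(d^{10/11})}$. To our knowledge, no $2^{o(d)}$-time algorithm was known, even for halfspaces with $0/1$ weights. We assume no margin and no bound on the weights. The result extends to integer grids, to Boolean functions of several halfspaces, and to local differential privacy.

Approximating halfspaces by features fixed in advance requires $2^{\Omega(d)}$ features, so our features depend on the data. They are low-degree moments on a tree of ellipsoids, which we grow by searching for non-Gaussian directions with statistical queries.
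\end{abstract}

\section{Introduction}
A standard way to release a large family of counting queries with differential privacy is linear approximation. One looks for features $\Phi_1,\dots,\Phi_r$ such that every query $f$ has coefficients $c_j$ with
\[ \Big| f(x)-\sum_{j=1}^r c_j\Phi_j(x)\Big|\le\alpha \qquad\text{for all } x\in\{0,1\}^d, \]
and then publishes a noisy average of each feature over the database. Thaler, Ullman, and Vadhan \cite{TUV} took the features to be low-degree monomials and released all conjunctions in time $2^{\wO(\sqrt d)}$. For halfspaces this method requires $r=2^{\Omega(d)}$, already for the queries $\sum_{j\in J}x_j\ge d/4$ with $J\subseteq[d]$ \cite{She}.

The problem of releasing halfspace queries goes back to Blum, Ligett, and Roth \cite{BLR}. They showed that $\poly(d)$ records suffice if running time is ignored, but their efficient algorithm is only guaranteed to be accurate on halfspaces with a large margin. Private multiplicative weights \cite{HR} needs no margin, but it maintains a distribution on all $2^d$ points. The faster algorithms of \cite{HRS,TUV,CTUW} apply to other query families or are accurate only on average over a distribution of queries. This leaves open whether all halfspaces can be released in time $2^{o(d)}$. We show that they can.

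\begin{theorem}
\label{thm:main}
There is a bound $T=2^{\wO(d^{10/11})}$ such that the following holds for every $\eps\in(0,1]$. Given $n\ge T/\eps$ records from $\{0,1\}^d$, an $\eps$-differentially private algorithm computes a summary in time $nT$. With probability $0.99$, for every halfspace, the fraction of records lying in it can be computed from the summary to within $0.01$ in time $T$.
\end{theorem}

More generally, we handle error $\alpha$, records in $\{0,\dots,\Delta\}^d$, and arbitrary Boolean functions of $k$ halfspaces, at the price of a factor $\poly(k,1/\alpha,\log(2d\Delta))$ in the exponent (Theorem~\ref{thm:formal}). As in \cite{TUV}, the required database size is comparable to the running time. We do not decide whether polynomial time is possible, and we have not optimized the constant $10/11$.

The idea of the proof is as follows. If few records lie close to the boundary of a halfspace, then a polynomial of degree $o(d)$ approximates the halfspace on most of them. If many do, then the data are far from Gaussian in the direction of its normal vector. We split the data into pieces on which every such direction correlates with a member of a short, computable list, and we split each piece further along each member of its list. A determinant potential bounds the total cost of the first kind of splitting, and a supermartingale bounds the number of rounds of the second.

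Several ingredients come from earlier work. Restricting the data to a region before applying a polynomial approximation is the strategy behind the agnostic learners for conjunctions in \cite{DKR,CPS}. Our potential is modeled on the outlier removal argument of Dunagan and Vempala \cite{DV}, and we reduce the dimension of a thin ellipsoid by basis reduction as in \cite{GLS}. Our quadratic tests follow the filtering method of robust statistics \cite{DKKLMS}, and reweighting by squares of random linear forms appears in \cite{BKS}. The vector $b(\theta)$ in Section~\ref{sec:directions} is a statistic from non-Gaussian component analysis \cite{BKSSM}; see also \cite{GVX}. The closest results for halfspaces are subexponential \emph{learning} algorithms, in the realizable \cite{APS} and agnostic \cite{Comp} settings. A learner returns a single hypothesis, whereas a summary must be accurate on all halfspaces at once, and our proof does not use these algorithms.

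\medskip
\textbf{Statement on AI Usage.} This note, including its proofs, was produced by an AI system.

\section{Preliminaries}
\paragraph{Conventions.}
Random variables appear in bold and logarithms are natural. We write $|\cdot|$ for the Euclidean norm of a vector and $\|\cdot\|$ for the Frobenius norm of a matrix or tensor. Running times count exact real operations, including eigendecompositions and sampling.

Let $D=d+1$ and $\calX=\{1\}\times\{0,\dots,\Delta\}^d\subseteq\Z^D$, so that affine functions of a record are linear on $\calX$. A \emph{$k$-halfspace query} is a function
\[ f(x)=G\big(\mathbf 1[v_1(x)>0],\dots,\mathbf 1[v_k(x)>0]\big), \]
where $G:\{0,1\}^k\to\{0,1\}$ and the $v_i$ are linear forms with integer coefficients. Every halfspace on $\calX$ has such a form. After replacing $v_i$ by $2v_i-1$, we may assume that no $v_i$ vanishes anywhere on $\calX$.

\subsection{Differential Privacy and Statistical Queries}
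An algorithm is \emph{$\eps$-differentially private} \cite{DMNS} if changing one record changes the probability of any set of outputs by a factor of at most $e^\eps$. In the \emph{local} model, the messages sent by each record holder must satisfy this condition on their own. Let $P$ be the empirical distribution of the database. A \emph{statistical query} of tolerance $\tau$ \cite{Kearns} is a function $\phi:\calX\to[-1,1]$, and it is answered by an arbitrary number within $\tau$ of $\E_{\bx\sim P}[\phi(\bx)]$. Privacy enters our argument only through the following standard simulation \cite{BDMN,KLNRS}.

\begin{claim}
\label{clm:privacy}
Let $T$ be large and $\eps\le1$. Any $T$ adaptively chosen statistical queries can be answered with $\eps$-differential privacy so that, with probability $0.999$, all answers have error at most $1/T$. It suffices that $n\ge T^3/\eps$, or that $n\ge T^6/\eps^2$ in the local model.
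\end{claim}

\begin{proof}
Add Laplace noise of scale $2T/(\eps n)$ to each average. Each answer is $(\eps/T)$-private, and the probability that some error exceeds $1/T$ is at most $T\exp(-\eps n/(2T^2))$. In the local model, every record holder instead adds Laplace noise of scale $2T/\eps$ to each of their own values. Chebyshev's inequality then bounds the failure probability by $8T^5/(\eps^2n)$.
\end{proof}

\subsection{Three Classical Results}

\begin{theorem}[Lenstra--Lenstra--Lov\'asz \cite{LLL}]
\label{thm:lll}
Given a lattice of rank $r$ with Gram determinant $\Gamma$, one can find in polynomial time a nonzero lattice vector of length at most $2^{(r-1)/4}\Gamma^{1/(2r)}$.
\end{theorem}

\begin{theorem}[Esseen \cite{Esseen}]
\label{thm:esseen}
For every real random variable $\bY$ and every interval $J$ of length $\lambda>0$,
\[ \Pr[\bY\in J]\le O(\lambda)\int_0^{1/\lambda}\big|\E[e^{\ii\xi\bY}]\big|\,d\xi. \]
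\end{theorem}

\begin{theorem}[Jackson, see \cite{Rivlin}]
\label{thm:jackson}
A $K$-Lipschitz function on $[-1,1]$ is uniformly approximated to within $\eta$ by an explicit polynomial of degree $O(1+K/\eta)$.
\end{theorem}

\section{The Construction}
We prove the following statement about statistical queries.

\begin{theorem}
\label{thm:formal}
Let $d,k,\Delta\ge1$ and $\alpha\in(0,1)$. There are a bound $T=\exp\big(d^{10/11}\poly(k,1/\alpha,\log(2d\Delta))\big)$ and a randomized algorithm such that, for every distribution $P$ on $\calX$,

$(i)$ the algorithm outputs a summary in time $T$, using at most $T$ statistical queries of tolerance $1/T$, each of which can be evaluated in time $T$;

$(ii)$ with probability $0.999$, for every $k$-halfspace query $f$, the value $\E_{\bx\sim P}[f(\bx)]$ can be computed from the summary to within $\alpha$ in time $T$.
\end{theorem}

Together with Claim~\ref{clm:privacy}, this gives Theorem~\ref{thm:main} and its extensions, in both the central and the local model. To keep privacy when the noise exceeds the tolerance, we clip queries to $[-1,1]$ and abort if a step is undefined or a resource bound is exceeded.

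\paragraph{Parameters.}
For a small absolute constant $c>0$, set
\[ \kappa=D^{1/11},\qquad \eta=c\alpha/k,\qquad L=\log(D\Delta),\qquad \Lambda=kL/\eta,\qquad \delta=\exp(-2\kappa^{10}). \]
From here on, $\wO(\cdot)$ hides powers of $\Lambda$, while $O(\cdot)$ and $\Omega(\cdot)$ hide absolute constants that do not depend on $c$. We assume that $D$ exceeds a sufficiently large constant power of $\Lambda$. Otherwise $|\calX|\le e^{DL}=e^{\wO(1)}$, and we can query the mass of every point.

Every set $S$ on which we condition will have mass $P(S)\ge\exp(-\wO(\kappa^{10}))$. Every function that we average will have at most $\exp(\wO(\kappa^{10}))$ entries, each of magnitude at most $\exp(\wO(\kappa^{10}))$. Queries of tolerance $\exp(-\wO(\kappa^{10}))$ therefore determine $P(S)$ to relative error $\delta$, and the conditional average to within $\delta$ in norm. We call these values \emph{estimates}, and we take estimates of symmetric matrices to be symmetric. The lower bound on the mass of a set will rely only on estimates made before we condition on it.

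\begin{definition}[Cell]
A \emph{cell} is a triple $(S,F,q)$. Here $S\subseteq\calX$ has positive mass, $F\subseteq\R^D$ is a rational subspace containing $S$, and $q$ is a positive definite quadratic form on $F$ with $q\le1$ on $S$. The \emph{initial cell} is $(\calX,\R^D,|x|^2/(D\Delta^2))$.
\end{definition}

When working in a cell, we write $r=\dim F$ and identify $F$ with $\R^r$ so that $|x|^2=r\,q(x)$. Thus $|x|^2\le r$ on $S$. We let $\bx$ and $\bx'$ be independent samples from $P$ conditioned on $S$, and we put
\[ M=\E[\bx\bx^\top],\qquad \bW=\bx\bx^\top-I,\qquad \bZ=\ip{\bx}{\bx'}. \]
Both $\|\bW\|$ and $|\bZ|$ are at most $r$.

\subsection{Shrinking the Ellipsoid}
Our first procedure shrinks the ellipsoid $\{q\le1\}$ whenever it can do so while keeping enough of the mass. It relies on a family of quadratic tests, which we now describe.

Let $\bg\in\R^r$ have $4$-wise independent coordinates that take the values $0,\sqrt3,-\sqrt3$ with probabilities $\frac23,\frac16,\frac16$. Such a vector can be supported on $\poly(D)$ points, and its moments of order at most $4$ are those of a standard Gaussian. For $g$ in its support, let $h_g(x)=1+(\ip gx^2-|x|^2)/r$. For all $x,x'\in S$,
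\begin{equation}
\label{eq:weights}
0\le h_g(x)\le4r\qquad\text{and}\qquad \E_{\bg}[h_{\bg}(x)h_{\bg}(x')]=1+2\ip x{x'}^2/r^2.
\end{equation}
A \emph{weight} is a product of at most $m=\lceil\kappa^6L^2\rceil$ functions $h_g$. There are $\exp(\wO(\kappa^6))$ weights. The \emph{tests} of a cell are the following symmetric matrices of Frobenius norm $1$:
\begin{itemize}[nosep]
\item $\pm Q_0$, where $Q_0$ is a top eigenvector of the estimate of the operator $Q\mapsto\E[\ip Q\bW\bW]$;
\item for each weight $\omega$, the normalized estimate of $\E[\omega(\bx)\bW]$, if that estimate is nonzero.
\end{itemize}

For a rational subspace $F'\subseteq F$, let $\det_q(F')$ be the Gram determinant under $q$ of a basis of the lattice $\Z^D\cap F'$. A \emph{move} changes a cell by the first of the following rules that applies.
\begin{enumerate}[label=(M\arabic*)]
\item Suppose $\det_q(F)>2^{D^2}$. Applied to the dual lattice, Theorem~\ref{thm:lll} gives a nonzero functional on $F$ that is integral on $\Z^D\cap F$ and has absolute value less than $1$ on $\{q\le1\}$. This functional vanishes on $S$. Replace $F$ by its kernel.
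\item Suppose the estimate of $M$ has least eigenvalue $\lambda\le1/\kappa$, with unit eigenvector $u$. If $\lambda\le D^{-12}$, set $\zeta=D^{-6}$ and call the move \emph{free}. Otherwise set $\zeta=1/4$. Replace $S$ and $q$ by
\[ S'=\{x\in S:\ip ux^2\le\zeta\},\qquad q'(x)=\frac{|x|^2+\ip ux^2}{r+\zeta}. \]
\item Suppose that, for some test $Q$ and some integer $1\le s\le r$, the estimate of $\Pr[\ip Q\bW\ge s]$ is at least $e^{-s/\kappa}$. Replace $S$ and $q$ by
\[ S'=\{x\in S:x^\top Qx\ge s+\Tr Q\},\qquad q'(x)=\frac{2|x|^2-x^\top Qx}{2r-s-\Tr Q}. \]
\end{enumerate}
Moves of type (M2) or (M3) that are not free are called \emph{paid}. In (M3) the set $S'$ is nonempty, so the denominator lies in $[r,3r]$. Hence in both (M2) and (M3) the result is a cell and $q/3\le q'\le3q$.

A cell is \emph{stable} if no move applies. A \emph{chain} is a sequence of cells that starts at the initial cell, in which each cell arises from its predecessor by a move or by replacing $S$ with a subset.

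\begin{claim}
\label{clm:chain}
A chain has fewer than $D^5$ moves. The product of $P(S')/P(S)$ over all of its moves is at least $\exp(-O(\kappa^{10}L))$.
\end{claim}

\begin{proof}
We first examine a single move. A move of type (M2) multiplies $\det_q(F)$ by $2(1+\zeta/r)^{-r}\ge e^{1/4}$. By Markov's inequality, it loses at most a $2D^{-6}$ fraction of the mass if it is free, and at most a $5/\kappa$ fraction otherwise. A move of type (M3) keeps at least a fraction $e^{-s/\kappa}-\delta\ge e^{-2s/\kappa}$. Since $-z-z^2\le\log(1-z)\le-z$ for $|z|\le1/2$, it increases $\log\det_q(F)$ by
\[ \log\det\Big(I-\frac Q2\Big)-r\log\Big(1-\frac{s+\Tr Q}{2r}\Big)\ge-\frac{\Tr Q}2-\frac14+\frac{s+\Tr Q}2\ge\frac s4. \]
So each paid move increases $\log\det_q(F)$ by some $\gamma\ge1/4$ and keeps at least a fraction $e^{-40\gamma/\kappa}$.

Whenever $q\le3$ on $S$, define the potential $\Psi(S,q)=-\log\det_{q/3}(\spn S)$. We claim that
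\begin{equation}
\label{eq:monotone}
0\le\Psi(S',q)\le\Psi(S,q)\qquad\text{for all }S'\subseteq S.
\end{equation}
Take a basis of the lattice $\Z^D\cap\spn S'$ and extend it to a vector space basis of $\spn S$ using points of $S$. The new vectors have length at most $1$ under $q/3$, so adding them does not increase the Gram determinant. The extended family generates a finite-index sublattice of $\Z^D\cap\spn S$, so its Gram determinant is at least $\det_{q/3}(\spn S)$. This proves the second inequality. The first follows by applying the second to $\emptyset\subseteq S'$.

Now consider a chain with at most $D^5$ moves. Its initial potential is $D\log(3D\Delta^2)\le3DL$. By \eqref{eq:monotone}, passing to a subset does not increase the potential, and (M1) leaves it unchanged. In (M2) and (M3) we have $q'\le3$ on $S$, so $\Psi(S',q')\le\Psi(S,q')$. A free move has $q'\ge q/(1+\zeta/r)$ and therefore increases the potential by at most $D^{-6}$. A paid move occurs only if $M$ is nonsingular. Then $\spn S=F$, and the potential drops by at least $\gamma$. The values $\gamma$ of the paid moves thus sum to at most $3DL+1$. The free moves together keep at least half of the mass, so the stated bound on the product holds.

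It remains to count the moves. At most $4(3DL+1)\le D^2$ of them are paid. In the original coordinates of $\R^D$, we therefore always have $q(x)\ge e^{-2D^2}|x|^2$ on $F$, and hence $\det_q(F)\ge e^{-2D^3}$. Moves (M2) and (M3) occur only when $\det_q(F)\le2^{D^2}$, and each multiplies this determinant by at least $e^{1/4}$. So at most $10D^3$ of them occur for each value of $\dim F$. The chain has at most $11D^4$ moves, and consequently no chain reaches $D^5$ moves.
\end{proof}

Stability gives us three moment bounds.

\begin{claim}
\label{clm:stable}
In a stable cell,

$(i)$ $M\succeq I/(2\kappa)$;

$(ii)$ $\E[\ip Q\bW^2]\le O(\kappa^2)\|Q\|^2$ for every symmetric matrix $Q$;

$(iii)$ $\E[\bZ^4\exp(|\bZ|/\kappa^8)]\le O(\kappa^2D^2)$.
\end{claim}

We will use $(ii)$ through the following consequences, which hold for every complex-valued function $\phi$ and every $u\in\R^r$:
\begin{equation}
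\label{eq:moments}
\big\|\E[\phi(\bx)\bW]\big\|^2\le O(\kappa^2)\E[|\phi(\bx)|^2],\qquad \|M-I\|\le O(\kappa),\qquad \E[\ip u\bx^4]\le O(\kappa^2)|u|^4.
\end{equation}
The first follows from Cauchy--Schwarz, the second is the case $\phi=1$, and the third comes from $Q=uu^\top$.

\begin{proof}[Proof of Claim~\ref{clm:stable}]
Part $(i)$ holds because (M2) does not apply. Because (M3) does not apply and $\|\bW\|\le r$, every test $Q$ satisfies
\begin{equation}
\label{eq:tail}
\Pr[\ip Q\bW\ge s]\le2e^{-s/\kappa}\qquad\text{for all integers }s\ge1.
\end{equation}
The tests $\pm Q_0$ give $\E[\ip{Q_0}\bW^2]=O(\kappa^2)$. This is within $2\delta$ of the maximum over all $Q$ of norm $1$, which proves $(ii)$.

For $(iii)$, choose an integer $K\ge\kappa^7$ with $K=O(\kappa^7L^3)$ and $2r(4r)^me^{-K/\kappa}\le1/2$. Let $\omega$ be a weight and $Q$ its test. By \eqref{eq:weights} and \eqref{eq:tail},
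\[ \big\|\E[\omega(\bx)\bW]\big\|\le\E[\omega(\bx)\ip Q\bW]+2\delta\le K\E[\omega(\bx)]+1. \]
The outer inequality is trivial if the estimate defining $Q$ is zero. Since $\|I\|\le K$, we get
\[ \big\|\E[\omega(\bx)\bx\bx^\top]\big\|^2\le8K^2\E[\omega(\bx)]^2+2. \]
Let $A_j=\E[(1+2\bZ^2/r^2)^j]\ge1$, and let $\boldsymbol\omega$ be a product of $j<m$ independent copies of $h_{\bg}$. By \eqref{eq:weights} we have $A_j=\E_{\boldsymbol\omega}\big[\E_{\bx}[\boldsymbol\omega(\bx)]^2\big]$ and
\[ A_{j+1}-A_j=\frac2{r^2}\E_{\boldsymbol\omega}\Big[\big\|\E_{\bx}[\boldsymbol\omega(\bx)\bx\bx^\top]\big\|^2\Big]\le\frac{20K^2}{r^2}A_j. \]
Hence $A_m\le\exp(20mK^2/r^2)$. We have $1+2z\ge e^z$ on $[0,1]$ and $40K^2\le\kappa^{16}$. So for $\kappa^8\le u\le r$, Markov's inequality gives
\[ \Pr[|\bZ|\ge u]\le\exp\Big(\frac{m(20K^2-u^2)}{r^2}\Big)\le\exp\Big(-\frac{mu^2}{2D^2}\Big)\le\exp\Big(-\frac{L^2}2\cdot\frac{u^2}{\kappa^{16}}\Big). \]
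For $u>r$ the probability is zero. The event $|\bZ|\ge\kappa^8$ therefore contributes at most $D^4\sum_{j\ge1}e^{j+1-L^2j^2/2}\le1$ to the expectation in $(iii)$. Its complement contributes at most $e\E[\bZ^4]$, which is $O(\kappa^2D^2)$ by \eqref{eq:moments} with $u=\bx'$.
\end{proof}

\subsection{Finding Non-Gaussian Directions}
\label{sec:directions}
Fix a stable cell. Let $\mu$ and $\Sigma$ be the mean and covariance of $\bx$, with estimates $\hat\mu$ and $\hat\Sigma$. Let $B$ be the span of the eigenvectors of $\hat\Sigma$ whose eigenvalues lie in $[1/2,2]$. Let $\Pi$ be the orthogonal projection onto $B$, and put $\by=\Pi\bx$.

We attach subspaces $V_0,V_1,\dots,V_\ell$ to the cell. The first is $V_0=B^\perp$. Since $\mu\mu^\top\preceq M$, \eqref{eq:moments} gives $\|\hat\Sigma-I\|\le\|M-I\|+|\mu|^2+\delta=O(\kappa)$, and so $\dim V_0=O(\kappa^2)$. To define the others, set
\[ t=\eta^2\kappa^{-8},\qquad \ell=\big\lceil D^3\exp(\eta^{-5}\kappa^8)\big\rceil,\qquad a(z)=\E\big[e^{\ii\ip z\by+t|\by|^2/2}\,\by\big]. \]
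Draw $\bz_1,\dots,\bz_\ell$ independently from $\calN(0,t\Pi)$. Let $U_j\subseteq B$ be the span of $\bz_j$, $\Pi\hat\mu$, and the real and imaginary parts of the estimate of $a(\bz_j)$. Let $V_j=\hat\Sigma^{-1}U_j$, with the inverse taken on $B$. Then $\dim V_j\le4$ for $j\ge1$.

For $\theta\in B$, consider the complex vector
\[ b(\theta)=\E\big[e^{\ii\ip\theta\by}(\by-\Pi\mu-\ii\theta)\big]. \]
It would vanish if $\by$ were Gaussian with covariance $\Pi$. The next claim says that our list approximately captures this vector for all $\theta$ in a ball, although the list is much smaller than a net of that ball.

\begin{claim}
\label{clm:list}
With probability at least $1-e^{-D^2}$, for every $\theta\in B$ with $|\theta|\le\eta^{-3/2}$ there is a $j\in[\ell]$ such that $b(\theta)$ is within distance $2\eta^2$ of $U_j+\ii U_j$.
\end{claim}

\begin{proof}
Fix $\theta$, and write $\phi=e^{\ii\ip\theta\by}$ and $\chi=\E[\phi]$. Let $\bz=\theta+\sqrt t\,\bg$, where now $\bg\sim\calN(0,\Pi)$. Define
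\[ e_g(y)=e^{\ii\sqrt t\ip gy+t|y|^2/2}-1-\ii\sqrt t\ip gy,\qquad R(g)=\E_{\bx}[\phi\,e_g(\by)\,\by]. \]
Using $\E[\phi\,\by\by^\top]=\chi\Pi+\Pi\E[\phi\bW]\Pi$, we obtain the identity
\begin{equation}
\label{eq:identity}
a(\bz)-\chi\Pi\mu-\ii\chi\bz=b(\theta)+\ii\sqrt t\,\Pi\E[\phi\bW]\bg+R(\bg).
\end{equation}
By \eqref{eq:moments}, the middle term on the right has mean square $O(t\kappa^2)$. For the last term, a Gaussian integral gives $\E_{\bg}[e_{\bg}(y)\overline{e_{\bg}(y')}]=e^{t\ip y{y'}}-1-t\ip y{y'}$. Expanding the exponential,
\[ \E_{\bg}[|R(\bg)|^2]=\sum_{j\ge2}\frac{t^j}{j!}\big\|\E[\phi\,\by^{\otimes(j+1)}]\big\|^2\le\sum_{j\ge2}\frac{t^j}{j!}\big\|\E[\phi\,\bx^{\otimes(j+1)}]\big\|^2, \]
where the inequality holds because projections do not increase norms. For $j=2$, we apply \eqref{eq:moments} to each function $\phi\,\bx_i$, and we bound $|\E[\phi\,\bx]|^2$ by the largest eigenvalue of $M$:
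\[ \big\|\E[\phi\,\bx^{\otimes3}]\big\|^2\le2\sum_{i=1}^r\big\|\E[\phi\,\bx_i\bW]\big\|^2+2r\,|\E[\phi\,\bx]|^2=O(\kappa^2D). \]
For $j\ge3$ we use $\|\E[\phi\,\bx^{\otimes(j+1)}]\|^2\le\E[|\bZ|^{j+1}]$. By Claim~\ref{clm:stable}$(iii)$, these terms sum to at most $t^3\E[\bZ^4e^{t|\bZ|}]=O(t^3\kappa^2D^2)$. So the total error in \eqref{eq:identity} has mean square
\[ O(t\kappa^2+t^2\kappa^2D+t^3\kappa^2D^2)=O(\eta^2\kappa^{-6}+\eta^4\kappa^{-3}+\eta^6)\le\eta^4/2. \]

Call $z$ \emph{good} for $\theta$ if $|a(z)-\chi\Pi\mu-\ii\chi z-b(\theta)|\le\eta^2$. By Markov's inequality, the good vectors have probability at least $1/2$ under $\calN(\theta,t\Pi)$. The density of this distribution with respect to $\calN(0,t\Pi)$ has second moment $e^{|\theta|^2/t}$. By Cauchy--Schwarz, the good vectors have probability at least $\frac14\exp(-\eta^{-5}\kappa^8)$ under $\calN(0,t\Pi)$. Thus some $\bz_j$ is good, except with probability $e^{-D^3/4}$.

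Finally, take a union bound over a $D^{-3}$-net of the ball $|\theta|\le\eta^{-3/2}$, of size $e^{O(D\log D)}$. The map $b$ is $O(D)$-Lipschitz on this ball. Passing to the net and to the estimates therefore adds at most $O(D^{-2})+2\delta\le\eta^2$ to the distance.
\end{proof}

Let $v(x)=\ip wx$ be one of the forms $v_i$, written in the coordinates of the cell. Put $\rho^2=\E[v(\bx)^2]$ and $\sigma^2=\Var[v(\bx)]$. We call $v$ \emph{ambiguous} in the cell if
\[ \Pr\big[|v(\bx)|\le\eta^2\rho\big]>\eta. \]
Fix an orthonormal basis of each $V_j$. The \emph{$j$-bin} of $x$ is obtained by projecting $x$ onto $V_j$ and rounding each coordinate down to a multiple of $D^{-3}$. The set $S$ meets at most $D^{4\dim V_j}$ of the $j$-bins.

\begin{claim}
\label{clm:progress}
Suppose that the event of Claim~\ref{clm:list} holds and that $v$ is ambiguous. Then $|v(x)|\le D\sigma$ for all $x\in S$, and there is a $j\in\{0,\dots,\ell\}$ such that
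\[ \E\big[\Var[v(\bx)\mid j\text{-bin of }\bx]\big]\le(1-\eta^6)\sigma^2
\quad\text{and}\quad
\Pr\big[|v(\bx)|\ge\sigma/4\big]\ge\begin{cases}\Omega(\kappa^{-4})&\text{if }j=0,\\ \Omega(\eta^2\kappa^{-2})&\text{if }j\ge1.\end{cases} \]
\end{claim}

\begin{proof}
We first show that $\sigma^2\ge\eta\rho^2/4$. This is clear if $\sigma^2\ge\rho^2/2$. Otherwise $|\E[v]|\ge\rho/\sqrt2$, so ambiguity gives $\Pr[|v-\E[v]|\ge\rho/2]>\eta$, and Chebyshev's inequality applies. By Claim~\ref{clm:stable}$(i)$,
\[ |w|^2\le2\kappa\rho^2\le8\kappa\sigma^2/\eta\le D\sigma^2. \]
This gives $|v|\le D\sigma$ on $S$.

For the variance bound, it suffices to find $j$ and $u\in V_j$ with
\begin{equation}
\label{eq:goal}
|u|\le\sqrt D\,\sigma\qquad\text{and}\qquad\Var[v(\bx)-\ip u\bx]\le(1-2\eta^6)\sigma^2.
\end{equation}
Indeed, the $j$-bin determines $\ip u\bx$ to within $D^{-2}\sigma$. The expected conditional variance is then at most $(1-2\eta^6+3D^{-2})\sigma^2$. Write $w=w_0+w_B$ with $w_0\in V_0$ and $w_B\in B$, and let $v=v_0+v_B$ be the corresponding decomposition.

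\medskip\noindent\emph{Case 1: $\Var[v_0]\ge\eta^4\sigma^2$.}
Since $w_0^\top\hat\Sigma w_B=0$, we have $|\Cov[v_0,v_B]|\le\delta D\sigma^2$. So \eqref{eq:goal} holds with $j=0$ and $u=w_0$. The Paley--Zygmund inequality, Claim~\ref{clm:stable}$(i)$, and \eqref{eq:moments} give
\[ \Pr[|v|\ge\sigma/4]\ge\Pr[v^2\ge\rho^2/2]\ge\frac{\rho^4}{4\E[v^4]}=\Omega(\kappa^{-4}). \]

\medskip\noindent\emph{Case 2: $\Var[v_0]<\eta^4\sigma^2$.}
The standard deviation of $v_B$ is within $\eta^2\sigma$ of $\sigma$. Every unit vector in $B$ gives a linear form of variance between $1/3$ and $3$, so $\sigma/2\le|w_B|\le2\sigma$. Let $\bar w=w_B/|w_B|$, let $\bY=\ip{\bar w}{\bx-\mu}$, and let $\psi(\xi)=\E[e^{\ii\xi\bY}]$.

Except with probability $\eta/4$, the value $v_0$ is within $2\eta^{3/2}\sigma$ of its mean. With probability more than $\eta$, we have $|v|\le\eta^2\rho\le2\eta^{3/2}\sigma$. Hence $\bY$ lies in a fixed interval of length $\lambda=16\eta^{3/2}$ with probability at least $3\eta/4$. Let $\beta$ be the maximum of $|\psi'(\xi)+\xi\psi(\xi)|$ on $[0,1/\lambda]$. Integrating the derivative of $e^{\xi^2/2}\psi(\xi)$ shows that, on this interval,
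\[ |\psi(\xi)|\le e^{-\xi^2/2}+\beta\int_0^\xi e^{(s^2-\xi^2)/2}\,ds\le e^{-\xi^2/2}+2\beta. \]
Theorem~\ref{thm:esseen} now gives $3\eta/4\le O(\lambda+\beta)$. As $\eta$ is small, $\beta=\Omega(\eta)$.

Let $\xi$ attain the maximum. Then
\[ \big|\ip{b(\xi\bar w)}{\bar w}\big|=\big|\E[e^{\ii\xi\bY}(\bY-\ii\xi)]\big|=\beta\qquad\text{and}\qquad|b(\xi\bar w)|\le\sqrt3+\xi\le\eta^{-3/2}. \]
Apply Claim~\ref{clm:list} to $\theta=\xi\bar w$, and take the real or imaginary part of the resulting approximation. This gives $j\ge1$ and $u_1\in U_j$ with $|\ip{u_1}{\bar w}|=\Omega(\eta)$ and $|u_1|\le2\eta^{-3/2}$. The vector $u_2=\hat\Sigma^{-1}u_1\in V_j$ has $|u_2|\le4\eta^{-3/2}$. Therefore $\Var[\ip{u_2}\bx]=O(\eta^{-3})$ and
\[ \big|\Cov[\ip{u_2}\bx,v]\big|\ge|\ip{u_1}{w_B}|-\delta|u_2||w|=\Omega(\eta\sigma). \]
Let $u$ be the multiple of $u_2$ that minimizes $\Var[v-\ip u\bx]$. This minimum is at most $(1-\Omega(\eta^5))\sigma^2$. Also $\Var[\ip u\bx]\le\sigma^2$ and $u\in B$, so $|u|\le\sqrt3\sigma$. This proves \eqref{eq:goal}.

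It remains to bound $\Pr[|v|\ge\sigma/4]$. We have $\E[v\cdot(v_B-\E[v_B])]=\sigma^2-\Cov[v,v_0]\ge(1-\eta^2)\sigma^2$. The event $|v|<\sigma/4$ contributes at most $(1+\eta^2)\sigma^2/4$ to this expectation. By H\"older's inequality and \eqref{eq:moments},
\[ \frac{\sigma^2}2\le\rho\cdot\E[(v_B-\E[v_B])^4]^{1/4}\cdot\Pr[|v|\ge\sigma/4]^{1/4}\le\frac{2\sigma}{\sqrt\eta}\cdot O(\sqrt\kappa\,\sigma)\cdot\Pr[|v|\ge\sigma/4]^{1/4}. \]
So the probability is $\Omega(\eta^2\kappa^{-2})$.
\end{proof}

\subsection{Building the Summary}
To \emph{decompose} a cell $(S,F,q)$, apply moves until a stable cell is reached, and output that cell. Then delete its points from $S$ and start again with the original $F$ and $q$. Stop when the estimated fraction of the original mass that remains is at most $D^{-3}$. The output cells are disjoint, and they miss at most a $2D^{-3}$ fraction of the mass.

We build a forest of stable cells. Its roots are obtained by decomposing the initial cell. To form the \emph{$j$-children} of a node $(S,F,q)$, split $S$ into its $j$-bins and discard the bins whose estimated conditional mass is at most $D^{-3-4\dim V_j}$. Then decompose $(S',F,q)$ for each remaining bin $S'$. The $j$-children are disjoint, and they miss at most a $4D^{-3}$ fraction of the mass of $S$. We label the edges leading to them by $j$. We form the $j$-children for every $j\in\{0,\dots,\ell\}$, subject to the budgets
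\[ N_0=\lceil\kappa^4\Lambda^{10}\rceil\qquad\text{and}\qquad N_1=\lceil\kappa^2\Lambda^{10}\rceil: \]
a path from a root may contain at most $N_0$ zero labels and at most $N_1$ nonzero labels.

The summary lists the forest. For each node it records $F$, $q$, the chosen coordinates, the estimate of $P(S)$, and the estimates of all moments of $\bx$ up to the degree $\wO(\kappa^6)$ used in Section~\ref{sec:answer}.

\begin{claim}
\label{clm:size}
The forest has $\exp(\wO(\kappa^{10}))$ nodes, and Theorem~\ref{thm:formal}$(i)$ holds.
\end{claim}

\begin{proof}
Every cell met in the construction is the end of a chain. By Claim~\ref{clm:chain}, the moves in this chain reduce the mass by a total factor of at most $\exp(O(\kappa^{10}L))$. Along an edge labeled $j$, we also pass to a bin and then to what remains of that bin during its decomposition. This costs a further factor $D^{O(1+\dim V_j)}$, and the first decomposition costs $D^{O(1)}$. So every cell has mass at least
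\[ p=\exp\big(-O(\kappa^{10}L+N_0\kappa^2L+N_1L)\big)=\exp(-\wO(\kappa^{10})), \]
as we promised when defining estimates.

Nodes with the same sequence of labels are disjoint, so there are at most $1/p$ of them. The number of label sequences is at most $2^{N_0+N_1+1}\ell^{N_1}=\exp(\wO(\kappa^{10}))$. This bounds the number of nodes. Each node takes fewer than $D^5$ moves to produce, and each move or node needs $\exp(\wO(\kappa^8))$ estimates. Membership of a point in any of our sets can be decided by replaying the construction so far on that point. All the resource bounds follow.
\end{proof}

In particular, the forest has at most $e^D$ nodes. With probability at least $0.999$, the event of Claim~\ref{clm:list} holds at all of them, and we assume this from now on.

\subsection{Answering a Query}
\label{sec:answer}
Let $\tau=\eta^2/\sqrt{2\kappa D}$. Apply Theorem~\ref{thm:jackson}, with error $\eta/2$, to the continuous function that equals $\eta/2$ on $[-1,0]$, equals $1-3\eta/2$ on $[\tau,1]$, and is linear in between. This gives a polynomial $H$ of degree $\wO(\kappa^6)$ with
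\[ 0\le H\le1-\eta\ \text{ on }[-1,1],\qquad H\le\eta\ \text{ on }[-1,0],\qquad H\ge1-2\eta\ \text{ on }[\tau,1]. \]
Expanding $H$ in Chebyshev polynomials shows that its coefficients have magnitude $\exp(\wO(\kappa^6))$.

Fix a $k$-halfspace query $f$ and a node $C=(S,F,q)$. Write $v_i(x)=\ip{w_i}x$ in the coordinates of $C$. The form $\bar v_i=v_i/(|w_i|\sqrt r)$ takes values in $[-1,1]$ on $S$. Define
\[ \pi_C(x)=\sum_{s\in G^{-1}(1)}\ \prod_{i=1}^kH\big((2s_i-1)\bar v_i(x)\big)-k\eta. \]
To interpret the sum, guess each bit $\mathbf 1[v_i(x)>0]$ independently: say $1$ with probability $H(\bar v_i(x))$, say $0$ with probability $H(-\bar v_i(x))$, and otherwise abstain. The sum is the probability that we never abstain and that $G$ accepts our guesses. Each guess is the wrong bit with probability at most $\eta$. If $|\bar v_i(x)|\ge\tau$, it is the right bit with probability at least $1-2\eta$. Therefore $-k\eta\le\pi_C\le f$ on $S$, and $\pi_C(x)\ge f(x)-3k\eta$ whenever $|\bar v_i(x)|\ge\tau$ for all $i$.

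Call $C$ \emph{resolved} if no $v_i$ is ambiguous in $C$. In that case Claim~\ref{clm:stable}$(i)$ gives $\Pr[|\bar v_i(\bx)|<\tau]\le\eta$ for each $i$, and so
\begin{equation}
\label{eq:resolved}
\E[\pi_C(\bx)]\ge\E[f(\bx)]-4k\eta.
\end{equation}

The polynomial $\pi_C$ has degree $\wO(\kappa^6)$, and the absolute values of its coefficients sum to $\exp(\wO(\kappa^6))$. From the summary we can thus compute a number $\est(C)$ within $\eta P(S)$ of $P(S)\E[\pi_C(\bx)]$. Working up from the leaves, let $\val(C)$ be the maximum of $\est(C)$ and of the sums
\[ \sum_{C'\text{ a $j$-child of }C}\val(C') \]
over the labels $j$ available at $C$. Our answer to the query is the sum of $\val$ over the roots. It is computed in time $\exp(\wO(\kappa^{10}))$.

\begin{claim}
The answer is within $8k\eta$ of $\E_{\bx\sim P}[f(\bx)]$.
\end{claim}

\begin{proof}
Since $\pi_C\le f$ and the $j$-children of a node are disjoint, induction gives $\val(C)\le P(S\cap f^{-1}(1))+\eta P(S)$ for every node. So the answer is at most $\E_P[f]+\eta$.

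For the lower bound, we route a record $\bx\sim P$ through the forest, starting at the root that contains it. The walk succeeds when it reaches a resolved node. At any other node, take the least $i$ for which $v_i$ is ambiguous, and take the label $j$ that Claim~\ref{clm:progress} gives for $v_i$. If the budget for this label is exhausted, the walk fails. Otherwise it makes a \emph{step for $i$} to the $j$-child containing $\bx$. The walk also fails if no root or no such child contains $\bx$. The labels depend only on the current node, so conditioned on reaching $(S,F,q)$, the record is distributed as $P$ conditioned on $S$.

The answer is at least the sum of $\est(C)$ over the nodes at which the walk can succeed, and these nodes are disjoint. By \eqref{eq:resolved}, the answer is at least
\[ \E_P[f]-(4k+1)\eta-\Pr[\text{the walk fails}]. \]
It remains to show that the walk fails with probability at most $3\eta$. The probability that $\bx$ is ever discarded is at most $4D^{-3}(N_0+N_1+1)\le\eta$, so we turn to the budgets.

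Fix $i$ and put $m_0=\lceil6\eta^{-6}\log D\rceil$. Consider a step for $i$ from a node where $v_i$ has variance $\sigma^2$. Call this step \emph{charged} if $|v_i(\bx)|\ge\sigma/4$. Condition on reaching that node. Let $\boldsymbol\sigma_s^2$ be the variance of $v_i$ at the node reached $s$ steps later, or zero if there is no such node. Let $\boldsymbol\nu_s$ be the number of these $s$ steps that are steps for $i$. Refining a partition or discarding some of its parts cannot increase the expected conditional variance. Together with Claim~\ref{clm:progress}, this shows that
\[ \boldsymbol\sigma_s^2\,(1-\eta^6)^{-\boldsymbol\nu_s} \]
is a nonnegative supermartingale with initial value $\sigma^2$.

Suppose that the step is charged and that at least $m_0$ further steps for $i$ follow it. At the node from which the $m_0$th of these is taken, $\boldsymbol\nu_s=m_0$ and $v_i$ is ambiguous. Claim~\ref{clm:progress} then gives $D\boldsymbol\sigma_s\ge|v_i(\bx)|\ge\sigma/4$. By the maximal inequality for nonnegative supermartingales, this event has conditional probability at most $16D^2(1-\eta^6)^{m_0}\le16D^{-4}$. Counting the last $m_0$ steps for $i$ separately, we see that the expected number of charged steps for $i$ is at most
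\[ m_0+16D^{-4}(N_0+N_1)\le m_0+1. \]

By Claim~\ref{clm:progress}, a step with label zero is charged with conditional probability $\Omega(\kappa^{-4})$, and any other step is charged with conditional probability $\Omega(\eta^2\kappa^{-2})$. Summing over $i$, the expected numbers of steps of the two kinds are at most
\[ O(km_0\kappa^4)\le\eta N_0\qquad\text{and}\qquad O(km_0\eta^{-2}\kappa^2)\le\eta N_1. \]
By Markov's inequality, each budget is exhausted with probability at most $\eta$.
\end{proof}

Since $8k\eta\le\alpha$, this proves Theorem~\ref{thm:formal}$(ii)$.

\begin{flushleft}
\begin{thebibliography}{BDMN05}

\bibitem[APS26]{APS}
J.~Alman, S.~Patel, and R.~A. Servedio.
Learning functions of halfspaces.
In \emph{STOC}, 2026. arXiv:2603.08700.

\bibitem[arX26]{Comp}
Subexponential-time agnostic learning of halfspace compositions.
Preprint, arXiv:2612.42369.

\bibitem[BDMN05]{BDMN}
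A.~Blum, C.~Dwork, F.~McSherry, and K.~Nissim.
Practical privacy: the SuLQ framework.
In \emph{PODS}, 2005.

\bibitem[BKS$^+$06]{BKSSM}
G.~Blanchard, M.~Kawanabe, M.~Sugiyama, V.~Spokoiny, and K.-R. M\"uller.
In search of non-Gaussian components of a high-dimensional distribution.
\emph{Journal of Machine Learning Research}, 7, 2006.

\bibitem[BKS17]{BKS}
B.~Barak, P.~K. Kothari, and D.~Steurer.
Quantum entanglement, sum of squares, and the log rank conjecture.
In \emph{STOC}, 2017.

\bibitem[BLR08]{BLR}
A.~Blum, K.~Ligett, and A.~Roth.
A learning theory approach to non-interactive database privacy.
In \emph{STOC}, 2008.

\bibitem[CPS25]{CPS}
X.~Chen, S.~Patel, and R.~A. Servedio.
A mysterious connection between tolerant junta testing and agnostically learning conjunctions.
Preprint, 2025.

\bibitem[CTUW14]{CTUW}
K.~Chandrasekaran, J.~Thaler, J.~Ullman, and A.~Wan.
Faster private release of marginals on small databases.
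In \emph{ITCS}, 2014.

\bibitem[DKK$^+$16]{DKKLMS}
I.~Diakonikolas, G.~Kamath, D.~M. Kane, J.~Li, A.~Moitra, and A.~Stewart.
Robust estimators in high dimensions without the computational intractability.
In \emph{FOCS}, 2016.

\bibitem[DKR25]{DKR}
I.~Diakonikolas, D.~M. Kane, and L.~Ren.
Faster algorithms for agnostically learning disjunctions and their implications.
In \emph{COLT}, 2025.

\bibitem[DMNS06]{DMNS}
C.~Dwork, F.~McSherry, K.~Nissim, and A.~Smith.
Calibrating noise to sensitivity in private data analysis.
In \emph{TCC}, 2006.

\bibitem[DV04]{DV}
J.~Dunagan and S.~Vempala.
Optimal outlier removal in high-dimensional spaces.
\emph{Journal of Computer and System Sciences}, 68(2), 2004.

\bibitem[Ess66]{Esseen}
C.-G. Esseen.
On the Kolmogorov--Rogozin inequality for the concentration function.
\emph{Zeitschrift f\"ur Wahrscheinlichkeitstheorie und Verwandte Gebiete}, 5, 1966.

\bibitem[GLS88]{GLS}
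M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver.
\emph{Geometric Algorithms and Combinatorial Optimization}.
Springer, 1988.

\bibitem[GVX14]{GVX}
N.~Goyal, S.~Vempala, and Y.~Xiao.
Fourier PCA and robust tensor decomposition.
In \emph{STOC}, 2014.

\bibitem[HR10]{HR}
M.~Hardt and G.~N. Rothblum.
A multiplicative weights mechanism for privacy-preserving data analysis.
In \emph{FOCS}, 2010.

\bibitem[HRS12]{HRS}
M.~Hardt, G.~N. Rothblum, and R.~A. Servedio.
Private data release via learning thresholds.
In \emph{SODA}, 2012.

\bibitem[Kea98]{Kearns}
M.~Kearns.
Efficient noise-tolerant learning from statistical queries.
\emph{Journal of the ACM}, 45(6), 1998.

\bibitem[KLN$^+$11]{KLNRS}
S.~P. Kasiviswanathan, H.~K. Lee, K.~Nissim, S.~Raskhodnikova, and A.~Smith.
What can we learn privately?
\emph{SIAM Journal on Computing}, 40(3), 2011.

\bibitem[LLL82]{LLL}
A.~K. Lenstra, H.~W. Lenstra, and L.~Lov\'asz.
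Factoring polynomials with rational coefficients.
\emph{Mathematische Annalen}, 261, 1982.

\bibitem[Riv81]{Rivlin}
T.~J. Rivlin.
\emph{An Introduction to the Approximation of Functions}.
Dover, 1981.

\bibitem[She11]{She}
A.~A. Sherstov.
The pattern matrix method.
\emph{SIAM Journal on Computing}, 40(6), 2011.

\bibitem[TUV12]{TUV}
J.~Thaler, J.~Ullman, and S.~Vadhan.
Faster algorithms for privately releasing marginals.
In \emph{ICALP}, 2012.

\end{thebibliography}
\end{flushleft}

\end{document}
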